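# Fractal disorder and critical phenomena: critical indices of the hierarchical magnet with quenched defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional hierarchical $n$-component magnet with dispersion law $|k|^{3/2+\varepsilon}$ and quenched defects of the random temperature type. The defects have the pair correlations of a fractal of dimension $D$. For small $\varepsilon$ and $D$ we control the renormalization group rigorously, without replicas and with rare ordered regions included. For $n\ge2$ we prove that above a threshold in $D$ the critical indices are exactly $\nu=2/(3-D)$ and $\gamma=(3+2\varepsilon)/(3-D)$. Below the threshold we determine them to first order in $\varepsilon$. For $n=1$ and independent defects we prove that the first correction is of order $\sqrt\varepsilon$, and we calculate it.

PACS: 64.60.ae, 75.10.Hk, 75.40.Cx

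## 1. Introduction

Frozen defects make the transition temperature of a crystal vary from place to place. By the Harris criterion [1], independent defects should change the critical indices when the specific heat of the ideal crystal diverges. Defects arranged on a fractal are correlated at all distances, so their effect can be stronger.

Gadjiev [2] proposed that the indices then depend on the fractal dimension. He represented the defects by a dispersion law $|k|^\sigma$ with $\sigma=3/2+\varepsilon$, and obtained in three dimensions

$$\nu^{-1}=\frac32+\varepsilon-\frac{2(n+2)}{n+8}\varepsilon=\frac32-\frac{n-4}{n+8}\varepsilon. \tag{1}$$

The Hamiltonian behind (1) contains no randomness. The formula is that of an ideal long-range magnet [3], which is now known to three loops [4].

When the randomness is kept, formal replica expansions predict new fixed points for independent defects [5], with an expansion in $\sqrt\varepsilon$ for $n=1$ [6]. For correlations decaying as $r^{-a}$ they predict $\nu=2/a$ [7, 8]. Long-range exchange is treated in this way in [9]. Such expansions do not control rare regions that are already ordered.

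Non-classical indices have been proved for ideal hierarchical [10] and long-range [11] magnets. With disorder there are the finite-size inequality $\nu\ge2/d$ [12], an expansion for Potts models on diamond lattices [13], and a proof of $\nu=2/a$ for an integrable percolation model [14]. We know of no proof of the predictions of [5–7] for a $|\varphi|^4$ magnet, hierarchical or not.

In this paper we prove them for the hierarchical form of the Hamiltonian of [2], with the defects included explicitly. We find the range in which (1) survives, and we obtain the dependence on the fractal dimension exactly. We use the Lee–Yang property of hierarchical models [15], which was applied to ideal systems in [16]. The main new ingredient is inequality (11), which holds for every arrangement of defects.

## 2. Defects of the random temperature type and the recursion for the partition function

Fix an integer $L\ge2$ and put $b=L^3$, $\mu=L^\sigma$, $\lambda=L^{-(3-\sigma)/2}$. Then $b\lambda^2=\mu$ and $b\lambda^4=L^{2\varepsilon}$. For small $\varepsilon>0$ we have $\lambda\le2/3$, $b\lambda^6\le1/2$ and $b\lambda^8\le1/7$.

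Divide $\mathbb N^3$ into nested cubes of side $L^j$, the blocks of level $j$. Let $B_j(x)$ be the block containing $x$, and let $\mathsf P_j$ average a function over each such block. On a block of level $N$ the spins $\varphi_x\in\mathbb R^n$ have the Gibbs weight $e^{-H}$, where

$$H=\tfrac12(\varphi,C_N^{-1}\varphi)+\sum_x\Big[\frac g8|\varphi_x|^4-\frac{t+\omega_x}2|\varphi_x|^2\Big],\qquad C_N=\sum_{j=0}^N\mu^j\mathsf P_j. \tag{2}$$

At wavelength $L^j$ the eigenvalue of $C_N^{-1}$ is of order $L^{-\sigma j}$. This is the dispersion law $|k|^\sigma$. With a small parameter $\eta$ and fixed $\bar g,\bar\Delta>0$, $\bar h\ge0$, we take

$$g=\bar g\eta,\qquad \omega_x=(\bar\Delta\eta)^{1/2}\psi_x+\sum_{j\ge1}h_j\psi_{B_j(x)},\qquad h_j=\bar h\eta L^{-(3-D)j/2}.$$

All the $\psi$ are independent. The $\psi_x$ have a fixed bounded symmetric law of variance one, and the $\psi_B$ are uniform on $[-1,1]$. For $\bar h>0$ the covariance of $\omega$ at hierarchical distance $r$ is of order $r^{D-3}$, as for the density of a fractal of dimension $D$.

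We write $\mathbb E$ for the average over defects. The susceptibility is $\chi_N=b^{-N}\langle(\sum_x\varphi_x^1)^2\rangle$. Put

$$\theta_n=\max\Big\{\frac{4-n}{4(n-1)},\ \frac{n-4}{n+8}\Big\}\qquad(n\ge2).$$

We consider two cases.

- **Case I.** Here $n\ge2$, $\eta=\varepsilon$ and $D=2\theta\varepsilon$, with $\theta\ne\theta_n$ fixed. Either $\theta,\bar h>0$, or $\theta=\bar h=0$. If $\theta>5/2$, we restrict $(\bar g,\bar\Delta,\bar h)$ to a nonempty open set described in section 5.
- **Case II.** Here $n=1$, $\eta=\sqrt\varepsilon$ and $\bar h=0$.

**Theorem.** *For all sufficiently small $\varepsilon$ there are a critical point $t_c$ and a correlation length $\xi(t)$, with $\xi(t_c)=\infty$, such that for all $N$ and all small $t_c-t\ge0$*

$$\mathbb E\chi_N(t)\asymp\min\{L^N,\xi(t)\}^\sigma. \tag{3}$$

*(a) In case I with $\theta>\theta_n$,*

$$\xi\asymp(t_c-t)^{-2/(3-D)},\qquad \lim_{N\to\infty}\mathbb E\chi_N\asymp(t_c-t)^{-(3+2\varepsilon)/(3-D)}.$$

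*(b) In case I with $\theta<\theta_n$, $\ \nu^{-1}=3/2-\theta_n\varepsilon+o(\varepsilon)$.*

*(c) In case II,*

$$\nu^{-1}=\frac32-\Big[\frac{2(L^3-1)}{9(L^3+4L^{3/2}+1)\log L}\Big]^{1/2}\sqrt\varepsilon+o(\sqrt\varepsilon).$$

The sign $\asymp$ means two-sided bounds with constants independent of $N$ and $t$. In (b) and (c), $\nu^{-1}$ stands for both the upper and the lower limit of $-\log(t_c-t)/\log\xi$ as $t\uparrow t_c$.

We now set up the recursion. Let $T_s$ be convolution with the Gaussian of covariance $s$ on $\mathbb R^n$, and write $z=|\phi|^2/2$. For a site put

$$F_x=T_1\exp\big\{(t+(\bar\Delta\eta)^{1/2}\psi_x)z-gz^2/2\big\}.$$

For a block $B$ of level $j+1$ with sub-blocks $B_1,\dots,B_b$ put

$$F_B(\,\cdot\,;t)=T_1\prod_{i=1}^bF_{B_i}(\lambda\,\cdot\,;t+h_{j+1}\psi_B).$$

The law of $F$ therefore evolves in three steps:

1. rescale and multiply $b$ independent copies;
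2. apply $T_s$ for $0\le s\le1$;
3. shift $t$ at random.

At any stage write $\log F=U(z)$, $U'(z)=\sum_{k\ge1}p_k(-z)^{k-1}$ and $q_k=\partial_tp_k$. Step 1 gives $p_k(0)=\lambda^{2k}\sum_ip_k^{(i)}$. In step 2, $\partial_sU=z(U''+U'^2)+\frac n2U'$, so

$$\dot p_k=k\Big[\sum_{i+l=k+1}p_ip_l-\Big(k+\frac n2\Big)p_{k+1}\Big]. \tag{4}$$

The operator $C_N$ is the covariance of $\sum_{j\le N}\lambda^j\zeta_{B_j(x)}$, where the $\zeta_B$ are independent standard Gaussians. So at level $N$ the function $F$ is the Gaussian average of the local weights in (2), with all spins translated by $\lambda^N\phi$. Moving the translation into the Gaussian density and differentiating twice gives

$$\chi_N=\mu^Nc_N(1+c_Np_1),\qquad c_N=\sum_{j=0}^N\mu^{-j}. \tag{5}$$

Here $p_1$ is evaluated at $t$ plus the disorder of the levels above $N$. This shift is at most $r_N=\sum_{j>N}h_j$ in modulus.

Also, $\mathbb E\chi_N$ is nondecreasing in $N$. Indeed, $C_{N-1}^{-1}-C_N^{-1}$ is a positive multiple of $\mathsf P_N$. The measure of a block is thus the product of the measures of its sub-blocks, reweighted by an increasing function of $|\sum_x\varphi_x|^2$.

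Below, $\Lambda=\log(1/\eta)$, and $\tilde O(\eta^a)$ means $O(\eta^a\Lambda^C)$. Constants do not depend on the level or on $t$. In sections 3–5 they do not depend on $\varepsilon$ either.

## 3. Zeros of the partition function and the influence of rare regions

The estimates of this section are deterministic.

**Lemma 1.** *At every stage $U'$ is nonincreasing on $[0,\infty)$, and $p_1$ is nondecreasing in each $t+\omega_x$. For $k\ge2$ and $z\ge0$,*

$$0\le p_k\le p_2^{k/2},\qquad p_{k+1}\le p_2^{1/2}p_k,\qquad 0\le q_k\le kp_3^{(k-1)/3}q_1, \tag{6}$$

$$p_1-p_2z\le U'(z)\le p_1-p_2z+p_3z^2,\qquad 0\le\partial_tU'(z)\le q_1. \tag{7}$$

*Proof.* The factor $e^{-gz^2/2}$ is the decreasing limit of $(1+z\sqrt{g/l})^le^{-z\sqrt{gl}}$ as $l\to\infty$. By dominated convergence it suffices to treat functions proportional to $e^{-\beta z}\prod_i(z+y_i)$ with $\beta,y_i>0$.

Step 1 preserves this class. The operator $T_s$ preserves the form of an exponential times a polynomial of given degree, and for distinct $y_i$ the heat equation gives

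$$\dot\beta=-\beta^2,\qquad \dot y_i=\frac n2+2\beta y_i+\sum_{l\ne i}\frac{2y_i}{y_i-y_l}.$$

In the variables $x_i=\sqrt{y_i}$ this reads $\dot x=\beta x+\nabla\Phi$, with

$$\Phi=\frac n4\sum_i\log x_i+\frac12\sum_{i<l}\log|x_i^2-x_l^2|.$$

Along the flow $\Phi$ is nondecreasing and $\sum y_i$ is bounded. Hence the $y_i$ stay positive and distinct. Multiple zeros follow by continuity.

Each $\dot y_i$ is increasing in $\beta$ and in every other $y_l$. By the comparison theorem for cooperative systems, the flow preserves the componentwise order of $(\beta,y_1\le y_2\le\dots)$. Step 1 does so too. Raising $t+\omega_x$ lowers the initial $\beta$ at $x$, so it lowers $\beta$ and raises every $a_i=1/y_i$ at all later stages. The assertions now follow from

$$U'=-\beta+\sum_i\frac{a_i}{1+a_iz},\qquad p_1=-\beta+\sum_ia_i,\qquad p_k=\sum_ia_i^k\quad(k\ge2).\qquad\square$$

We measure local order by $S=\sup_{z\ge0}\sqrt{2z}\,U'(z)$. This is the maximum of $v=\partial_r\log F$, where $r=|\phi|$. It vanishes if $p_1\le0$. In step 2,

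$$\partial_sv=\tfrac12v_{rr}+\Big(\frac{n-1}{2r}+v\Big)v_r-\frac{n-1}{2r^2}v.$$

We have $v=0$ at $r=0$. For large $r$ we have $v<0$, uniformly in $s\le1$, because $F\to0$ and $U'$ is monotone. By the maximum principle $S(s)\le S(0)$.

Write $S=S(0)$, and let $\pi_s(dy)\propto F_0(y)e^{-|y|^2/2s}dy$, where $F_0$ is the function at $s=0$. The numbers $p_1(s)+1/s$ and $p_k(s)$, $k\ge2$, are constant multiples of the even cumulants of $y^1/s$ under $\pi_s$. The density of $|y|/\sqrt s$, divided by $r^{n-1}e^{Sr-r^2/2}$, is nonincreasing. Its moment of order $k$ is therefore at most $C_k(1+S)^k$. Consequently

$$|p_k(s)|\le C_ks^{-k}(1+S)^{2k},\qquad p_1(1)\ge-1,\qquad q_1(1)\le C(1+S)^4q_1(0). \tag{8}$$

The last bound uses (7) and $q_1(1)=n^{-1}\mathrm{Cov}_{\pi_1}(|y|^2,\partial_t\log F_0)$.

Taking $z=p_1/2p_2$ in (7) gives $(p_1^+)^3\le4S^2p_2$. Together with (8), this yields

$$\int_0^1p_1^+\,ds\le CS^{2/3}(1+S)^{4/3}. \tag{9}$$

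For $0\le\ell\le1$ put $\ell(s)=\mu\ell/(1+s\mu\ell)$. Since $\dot p_1\le p_1^2$ and $\dot\ell(s)=-\ell(s)^2$,

$$p_1(s)+\ell(s)\le\lambda^2\sum_i(p_1^{(i)}+\ell)\,\exp\int_0^s\big(p_1(s')-\ell(s')\big)ds'. \tag{10}$$

Define two measures of the size of a block:

$$M=\max\{KS,\ (p_1^+)^{1/2},\ p_2^{1/4},\ \Lambda^{-1}(p_1^-)^{1/2}\},\qquad R_\ell=\max\{KS,\ ((p_1+\ell)^+)^{1/2}\}.$$

Primes will denote values after steps 1 and 2.

**Lemma 2.** *For a sufficiently large constant $K$ and all small $\eta$,*

$$M'\le\tfrac34\sum_{i=1}^bM^{(i)},\qquad R'_{\ell(1)}\le\tfrac34\sum_{i=1}^bR^{(i)}_\ell. \tag{11}$$

*Proof.* After step 1, $M$ and $R_{\ell(0)}$ are at most $\lambda\le2/3$ times the corresponding sums. It remains to show that step 2 costs at most a factor $9/8$.

By (9), choose $S_0>0$ so that $\exp(4\int p_1^+ds)\le9/8$ when $S\le S_0$. If $S>S_0$, then by (8) every entry at $s=1$ is at most $KS$, provided $K$ is large.

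If $S\le S_0$, then (10) and $\dot p_2\le4p_1^+p_2$ control all entries except $p_1^-$. For that entry,

$$p_1^-(1)\le\min\{1,\ p_1^-(0)+Cp_2(0)\}\le(\Lambda^2+C)M(0)^2.\qquad\square$$

## 4. Renormalization group analysis

Put $m=\mathbb Ep_1$ and $X=p_1-m$. The running couplings are

$$u=\mathbb Ep_2,\qquad \Delta=\mathbb EX^2,\qquad Z=\mathbb Eq_1=\partial_tm.$$

We also need the moments

$$v_1=\mathbb Ep_3,\quad v_2=\mathbb EXp_2,\quad v_3=\mathbb EX^3,\quad v_4=\mathbb Eq_2,\quad v_5=\mathbb EXq_1,\quad v_6=\mathbb EX^4-3\Delta^2.$$

Let $c=c_j$ at level $j$, and $c=c_j/\mu+s$ during the next step 2. Define

$$\hat u=\frac u{(1+cm)^4},\qquad \hat\Delta=\frac\Delta{(1+cm)^4},\qquad \hat Z=\frac Z{(1+cm)^2}.$$

Fix $t_0$ and a constant $K_1$, and put $m_-=\eta^{1/2}\Lambda^3$. Level $j$ is called *admissible* if at $t=t_0$

$$-m_-\le m\le\eta^{1/2},\qquad \eta/K_1\le\hat u\le K_1\eta,\qquad \hat\Delta\le K_1\eta,\qquad h_j\hat Z\le K_1\eta. \tag{12}$$

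Because of step 3, level $j$ must be followed on the whole window $I_j=[t_0-r_j,t_0+r_j]$. Put $\delta=\eta^{1/4}\Lambda$, and fix $\rho>0$ with $(1+\rho)^b(b^{-1}+\rho)\le1/4$. On $I_j$ we shall propagate $Z>0$ and

$$\mathbb Ee^{M/\delta}\le1+\rho,\qquad \mathbb E\big[(q_1/Z-1)^2e^{M/\delta}\big]\le\eta^{1/2},\qquad \mathrm{Var}\,p_2\le\eta^{5/2}. \tag{13}$$

Let $\mathcal E_j$ be the supremum over $I_j$ of

$$\frac{|v_1-3cu^2|+|v_2-4cu\Delta|+|v_3-6c\Delta^2|+|v_6|}{\eta^2}+\frac{|v_4-4cuZ|+|v_5-2c\Delta Z|}{\eta Z}.$$

With oscillations taken over $I_j$, let

$$\Omega_j=\eta^{-2}(\operatorname{osc}\hat u+\operatorname{osc}\hat\Delta)+\eta^{-1}\operatorname{osc}\log\hat Z.$$

Finally put $e_j=0.8^j+\eta^{1/5}$ and $\kappa_j=c_j/\mu+1/2$.

**Proposition.** *Let $\eta$ be small, and let levels $0,\dots,j$ be admissible. Then (13) and $\mathcal E_i+\Omega_i=O(e_i)$ hold at all levels $i\le j+1$. At $t_0$,*

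$$\begin{aligned}
m_{j+1}&=\mu m_j+\tilde O(\eta),\\
\hat u_{j+1}&=L^{2\varepsilon}\hat u_j\big[1+\kappa_j(12\hat\Delta_j-(n+8)\hat u_j)\big]+O(\eta^2e_j),\\
\hat\Delta_{j+1}&=L^{2\varepsilon}\hat\Delta_j\big[1+\kappa_j(8\hat\Delta_j-2(n+2)\hat u_j)\big]+\tfrac13h_j^2\hat Z_j^2+O(\eta^2e_j),\\
\hat Z_{j+1}&=\mu\hat Z_j\big[1+\kappa_j(2\hat\Delta_j-(n+2)\hat u_j)+O(\eta e_j)\big].
\end{aligned} \tag{14}$$

*Proof.* Assume (13) and $\mathcal E_j,\Omega_j\le\Lambda$ at level $j$. Since $\hat Z=\partial_t[m/(1+cm)]$, the mean $m$ varies by $O(\eta)$ over $I_j$. So (12) holds on all of $I_j$, up to factors $1+o(1)$.

*Step 1.* Give $p_k$ and $q_k$ the weight $k$. By independence, a joint cumulant of total weight $k$ is multiplied by $b\lambda^{2k}$. The product $cm$ is unchanged. Thus $\hat u,\hat\Delta$ are multiplied by $L^{2\varepsilon}$, and $\hat Z$ by $\mu$. Each term of $\mathcal E_j$ is at least halved, while $v_6$ and $\mathrm{Var}\,p_2$ are divided by at least 7.

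Put $\Sigma=\sum_iM^{(i)}$ and $Y=q_1/Z-1$. Since $\mathbb EY=0$, the Cauchy–Schwarz inequality gives

$$(\mathbb EYe^{M/\delta})^2=\big(\mathbb EY(e^{M/\delta}-1)\big)^2\le\rho\eta^{1/2}.$$

Expanding the square of $b^{-1}\sum_iY^{(i)}$, we obtain

$$\mathbb E\big[(q_1(0)/\mu Z-1)^2e^{\Sigma/\delta}\big]\le(1+\rho)^b(b^{-1}+\rho)\eta^{1/2}\le\tfrac14\eta^{1/2}. \tag{15}$$

*Step 2: moments.* Let $G=\{\Sigma\le\delta\Lambda^2\}$. At $s=0$ and $s=1$, the quantities $|p_k|$ and $q_k/q_1(0)$ are bounded by polynomials in $\Sigma$ and $\Lambda$, by (6) and (8). By (13) and (15), conditioning on $G$ therefore changes the moments used below by less than any power of $\eta$, with $q_k$ measured in units of $Z$. We compute them conditionally on $G$.

On $G$ we have $|p_1|+p_2^{1/2}=\tilde O(\eta^{1/2})$ at $s=0$. This persists up to $s=1$, because by (4) and (6) the derivative of this sum is bounded by a constant times its square. Hence

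$$\dot p_1=\tilde O(\eta),\qquad \dot p_2=\tilde O(\eta^{3/2}),\qquad \dot q_1=\tilde O(\eta^{1/2})q_1.$$

Throughout the step, the standard deviation of $p_2$ is at most $\frac12\eta^{5/4}$, and that of $q_1$ is $O(\eta^{1/4})Z$. Equation (4) gives $v_1,v_2,v_3=\tilde O(\eta^2)$. Then (6) gives

$$\mathbb Ep_4=\tilde O(\eta^{5/2}),\qquad \mathbb Eq_3\le3\big(\mathbb Ep_3^{4/3}\,\mathbb Eq_1^2\big)^{1/2}=\tilde O(\eta^{5/4})Z.$$

The $t$-derivative of (4) now gives $v_4=\tilde O(\eta)Z$. Using these bounds and $p_3,q_2\ge0$, we find

$$\begin{aligned}
\dot v_1&=\mathbb E\big[6p_1p_3+3p_2^2-\tfrac32(n+6)p_4\big]=3u^2+\tilde O(\eta^{9/4}),\\
\dot v_2&=\mathrm{Cov}(\dot p_1,p_2)+\mathbb EX\big[4p_1p_2-(n+4)p_3\big]=4u\Delta+\tilde O(\eta^{9/4}),\\
\dot v_3&=3\,\mathrm{Cov}\big(X^2,X^2+2mX-\tfrac{n+2}2p_2\big)=6\Delta^2+3v_6+\tilde O(\eta^{9/4}),\\
\dot v_4&=\mathbb E\big[4q_1p_2+4p_1q_2-(n+4)q_3\big]=4uZ+\tilde O(\eta^{5/4})Z,\\
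\dot v_5&=\mathrm{Cov}(\dot p_1,q_1)+\mathbb EX\big[2p_1q_1-\tfrac{n+2}2q_2\big]=2\Delta Z+\tilde O(\eta^{5/4})Z,
\end{aligned}$$

and $\dot v_6=\tilde O(\eta^{5/2})$. Since $\dot c=1$, the expression defining $\mathcal E$ stays below $\frac47\mathcal E_j+\tilde O(\eta^{1/4})$.

With $\Gamma=\Delta-\frac{n+2}2u$, the couplings obey exactly

$$\begin{aligned}
\dot m&=m^2+\Gamma,&\dot u&=4mu+4v_2-(n+4)v_1,\\
\dot\Delta&=4m\Delta+2v_3-(n+2)v_2,\quad&\dot Z&=2mZ+2v_5-\tfrac{n+2}2v_4.
\end{aligned} \tag{16}$$

Also $\partial_s\log(1+cm)=m+c\Gamma/(1+cm)$, so the terms $4mu$, $4m\Delta$, $2mZ$ cancel in the equations for $\hat u,\hat\Delta,\hat Z$. We insert the approximate values of $v_1,\dots,v_5$ and use $\int_0^1c\,ds=\kappa_j$. This gives (14) for the primed quantities at every $t\in I_j$, without the term in $h_j$ and with $\mathcal E_j+\eta^{1/5}$ in place of $e_j$.

*Step 2: rare regions.* By Chebyshev's and Markov's inequalities, with probability $1-o(1)$ we have

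$$|p_1'-m'|\le(\eta\Lambda)^{1/2},\qquad u'/2\le p_2'\le2u',\qquad p_3'\le\eta^{7/4}.$$

If $p_1'>0$ on this event, then $4p_1'p_3'\le p_2'^2$. The upper bound in (7) is then nonpositive at $z=2p_1'/p_2'$. By monotonicity,

$$S'\le2p_1'^{3/2}p_2'^{-1/2}=O(\eta^{1/4}\Lambda^{3/4}).$$

Thus $M'/\delta\to0$ in probability as $\eta\to0$, uniformly in $j$ and $t$. Lemma 2 gives $\mathbb Ee^{4M'/3\delta}\le(1+\rho)^b$. By uniform integrability, $\mathbb Ee^{M'/\delta}=1+o(1)$.

On $G$ we have $q_1'=q_1(0)(1+\tilde O(\eta^{1/2}))$. Off $G$ we use (8) and $M'\le\frac34\Sigma$; there $(1+\Sigma)^8e^{-\Sigma/4\delta}$ is smaller than any power of $\eta$. So (15) gives

$$\mathbb E\big[(q_1'/Z'-1)^2e^{M'/\delta}\big]\le\tfrac13\eta^{1/2}.$$

All of (13) is restored with a margin.

*Step 3.* For $t\in I_{j+1}$ the new law is the mixture of the primed laws at the points $t+h_{j+1}\psi\in I_j$. The variable $d=m'(t+h_{j+1}\psi)-m_{j+1}(t)$ has mean zero and size $O(\eta)$. Over $I_j$, the functions $u',\Delta'$ oscillate by $\tilde O(\eta^2)$, and $\log Z'$ by $\tilde O(\eta)$. Hence (13) persists.

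Besides being averaged, $\Delta$ gains $\mathbb Ed^2=\frac13h_{j+1}^2Z'^2+\tilde O(\eta^3)$. The moments $v_2,v_3,v_5$ gain, respectively,

$$\mathbb E[du']=\tilde O(\eta^3),\qquad \mathbb E[3d\Delta'+d^3]=\tilde O(\eta^3),\qquad \mathbb E[dZ']=\tilde O(\eta^2)Z,$$

and $v_6$ gains $\tilde O(\eta^3)$. Therefore

$$\mathcal E_{j+1}\le\tfrac34\mathcal E_j+\eta^{1/5}.$$

In the same way, $\hat u_{j+1}$ and $\hat\Delta_{j+1}$ are the averages of $\hat u'$ and $\hat\Delta'+\frac13h_{j+1}^2\hat Z'^2$, up to $\tilde O(\eta^3)$. Likewise $\log\hat Z_{j+1}$ is the average of $\log\hat Z'$, up to $\tilde O(\eta^2)$. Here $h_{j+1}\hat Z'=h_j\hat Z_j(1+\tilde O(\eta))$.

For two points of $I_{j+1}$ the averaging measures differ in total variation by at most

$$r_{j+1}/h_{j+1}=(L^{(3-D)/2}-1)^{-1}<0.6.$$

(If $\bar h=0$, the window is a point and step 3 is absent.) Therefore

$$\Omega_{j+1}\le\tfrac34\Omega_j+C(\mathcal E_j+\eta^{1/5}).$$

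Each average differs from the value at $t_0$ by at most the oscillation.

*Level zero.* Here we begin at step 2, with $c=0$, $p_2=g$, $q_1=1$ and $p_3=q_2=0$. Then $v_1=\dots=v_5=0$ and $v_6=O(\eta^2)$. For $-2m_-\le t\le2\eta^{1/2}$, the same estimates give (13), $\mathcal E_0+\Omega_0=O(1)$ and $m_0=t+\tilde O(\eta)$. By monotonicity of $m_0$, this range contains $I_0$ whenever level zero is admissible.

The two recursive inequalities now give $\mathcal E_i+\Omega_i=O(e_i)$. This closes the induction and proves (14). $\square$

## 5. Fixed points of the renormalization group equations

We show that the last three conditions in (12) hold for as long as the first does, and we find the growth of $Z_j$. Put $\kappa=\lim\kappa_j=(\mu+1)/(2(\mu-1))$.

**Case I.** Let $\varsigma=2\varepsilon\log L$ and

$$x=\kappa\hat u_j/\varsigma,\qquad y=\kappa\hat\Delta_j/\varsigma,\qquad w=\kappa h_j^2\hat Z_j^2/3\varsigma^2.$$

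Then (14) is an Euler step of length $\varsigma$, with error $O(\varsigma e_j)$, for the system

$$\begin{aligned}
\dot x&=x\,[1-(n+8)x+12y],\\
\dot y&=y\,[1-2(n+2)x+8y]+w,\\
\dot w&=w\,[1+\theta-2(n+2)x+4y].
\end{aligned} \tag{17}$$

These are the equations of [7], in other variables. As $\varepsilon\to0$, the initial point tends to $(\bar g,\bar\Delta,\bar h^2)$, up to fixed positive factors. There are three regimes.

*Correlated defects, $\theta>\theta_n$.* The fixed point is

$$x_*=\frac{2+3\theta}{5n+4},\qquad y_*=\frac{(n+8)\theta+4-n}{4(5n+4)},\qquad W=\frac{w_*}{y_*}=\frac{4(n-1)\theta+n-4}{5n+4}.$$

All three numbers are positive. The characteristic polynomial $\zeta^3+A_1\zeta^2+A_2\zeta+A_3$ of the linearization has

$$A_1=1+\theta,\qquad A_2=16(n-1)x_*y_*+W(1+8y_*),\qquad A_3=4(2+3\theta)y_*W.$$

Since $4(n-1)x_*>W$,

$$A_1A_2-A_3=(1+\theta+4y_*)W+4(1+\theta)y_*\big[4(n-1)x_*-W\big]>0.$$

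The point is linearly stable by the Hurwitz criterion.

*Short-range disorder, $\theta<\theta_n$ and $n=2,3$.* The fixed point is $x_*=1/(4(n-1))$, $y_*=\theta_n/4$, $w_*=0$. One eigenvalue is $\theta-\theta_n<0$. The other two have sum $-1-4y_*<0$ and product $16(n-1)x_*y_*>0$.

*Ideal crystal, $\theta<\theta_n$ and $n\ge5$.* The fixed point is $x_*=1/(n+8)$, $y_*=w_*=0$. Its eigenvalues are $-1$, $-\theta_n$ and $\theta-\theta_n$.

For $\theta>5/2$, the open set in case I is defined by requiring the limiting initial point to lie in the basin of the stable point. For $\theta\le5/2$ this is automatic. To see it, use $Y=(y/x,\,1/x,\,w/xy)$ and divide the vector field by $x$. Then (17) becomes $\dot Y_i=Y_if_i$, with

$$f_1=4-n-4Y_1+Y_3,\quad f_2=n+8-12Y_1-Y_2,\quad f_3=n+8-16Y_1+(\theta-1)Y_2-Y_3.$$

Let $Y^*$ be the image of the fixed point; in the third regime take $Y^*=(0,n+8,\theta(n+8))$. In every regime $f_i(Y^*)\le0$, with equality when $Y_i^*>0$. Put $a=Y-Y^*$ and $V=\sum_i k_i(Y_i-Y_i^*\log Y_i)$, with $(k_1,k_2,k_3)=(20,1,1)$. Then

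$$-\dot V\ge80a_1^2+a_2^2+a_3^2+12a_1a_2-4a_1a_3-(\theta-1)a_2a_3.$$

Minimizing over $a_1$ leaves $0.55a_2^2+0.95a_3^2-(\theta-1.3)a_2a_3$. The form is therefore positive definite for $0\le\theta\le5/2$. Sublevel sets of $V$ are bounded and keep $Y_2$ away from zero. Hence the change of time is harmless and $Y\to Y^*$.

In the discrete flow, the errors $\varsigma\,0.8^j$ sum to $O(\varepsilon)$, and the remaining errors are $o(1)$ per unit time. We apply Gronwall's inequality until the orbit reaches a small neighbourhood of the stable point, and a quadratic Lyapunov function afterwards. The discrete trajectory thus stays within $o(1)$ of the orbit of (17), uniformly in $j$. This fixes $K_1$.

For $\theta>\theta_n$, the variable $w$ stays between two positive constants. By its definition,

$$Z_j\asymp L^{(3-D)j/2}. \tag{18}$$

There is no error in this exponent. For $\theta<\theta_n$ we have $2(n+2)x_*-4y_*=1+\theta_n$. So beyond a level depending only on $\varepsilon$,

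$$\log_L(\hat Z_{j+1}/\hat Z_j)=3/2-\theta_n\varepsilon+o(\varepsilon). \tag{19}$$

**Case II.** For $n=1$, the brackets $12\hat\Delta-9\hat u$ and $8\hat\Delta-6\hat u$ in (14) are proportional. We need the next order.

Write $[k_1\dots k_r]$ for the joint cumulant of $p_{k_1},\dots,p_{k_r}$, conditioned on $G$ as before. Cumulants of weight $k$ are $\tilde O(\eta^{k/2})$. By (4) and the product formula for cumulants, the derivative of such a cumulant is a linear combination of cumulants of weight $k+1$ and of products of two cumulants of total weight $k+1$.

We use the following rule repeatedly. Suppose a bounded quantity is at least halved in step 1 and otherwise changes by $\tilde O(\eta^a)$ per level. Then it is $\tilde O(\eta^a)$ after $O(\Lambda)$ levels. During these initial levels $\hat u$ and $\hat\Delta$ change only by a factor $1+O(\eta\Lambda)$.

One application bounds weight $k$ by $\tilde O(\eta^{(k+1)/2})$ for $3\le k\le6$. A second bounds weight 4 by $\tilde O(\eta^3)$ and weight 5 by $\tilde O(\eta^{7/2})$. The equations of weight 3 are exactly

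$$\begin{aligned}
\dot v_1&=6mv_1+3u^2+6[13]+3[22]-\tfrac{21}2[4],\\
\dot v_2&=6mv_2+4u\Delta+5[112]-\tfrac32[22]-5[13],\\
\dot v_3&=6mv_3+6\Delta^2+3[1111]-\tfrac92[112].
\end{aligned} \tag{20}$$

Let $\tilde c=c/(1+cm)$, so that $\partial_s\tilde c=1-2m\tilde c-\tilde c^2\Gamma$. Put

$$E_1=v_1-3\tilde cu^2,\qquad E_2=v_2-4\tilde cu\Delta,\qquad E_3=v_3-6\tilde c\Delta^2.$$

By (16) and (20), $\dot E_i=6mE_i+\tilde O(\eta^3)$. Two applications of the rule give $E_i=\tilde O(\eta^3)$.

Equation (4) and the rule now determine the cumulants of weight 4, up to $\tilde O(\eta^{7/2})$:

| Cumulant | Derivative | Value |
|---|---|---|
| $[4]$ | $8uv_1$ | $12c^2u^3$ |
| $[13]$ | $6\Delta v_1+6uv_2$ | $21c^2u^2\Delta$ |
| $[22]$ | $8uv_2$ | $16c^2u^2\Delta$ |
| $[112]$ | $12\Delta v_2+4uv_3$ | $36c^2u\Delta^2$ |
| $[1111]$ | $24\Delta v_3$ | $72c^2\Delta^3$ |

Substitution in (20), with (16), gives $\dot E_i=c^2\Pi_i+\tilde O(\eta^{7/2})$, where

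$$\Pi_1=81u^2\Delta-\tfrac{81}2u^3,\qquad \Pi_2=72u\Delta^2-27u^2\Delta,\qquad \Pi_3=78\Delta^3-27u\Delta^2.$$

Let $f(c)=\frac13[c^3+\mu(\mu+1)(\mu-1)^{-3}]$. Its derivative is $c^2$, and $f(c/\mu)=f(c)/\mu$ at $c=\mu/(\mu-1)=\lim c_j$. The rule therefore gives $E_i=f\,\Pi_i+\tilde O(\eta^{7/2})$.

Put $r=\hat\Delta/\hat u$ and $Q=\hat\Delta^3/(\eta\hat u^2)$, so that $\hat u=\eta Qr^{-3}$. In $\partial_s\log Q$ the terms containing $m$ and $\tilde c$ cancel exactly. For $r,Q$ in a compact subset of $(0,\infty)$, this leaves

$$\partial_s\log Q=\frac{3(2E_3-3E_2)}\Delta-\frac{2(4E_2-5E_1)}u=-54f\,(3u^2-4u\Delta+2\Delta^2)+\tilde O(\eta^{5/2}).$$

The integral of $f$ over a step tends to

$$\bar f=\frac{(\mu+1)(\mu^2+4\mu+1)}{12(\mu-1)^3}.$$

Since $\varepsilon=\eta^2$, we arrive at

$$\begin{aligned}
\log(r_{j+1}/r_j)&=\eta\,\big[\kappa Qr^{-3}(3-4r)+o(1)\big],\\
\log(Q_{j+1}/Q_j)&=\eta^2\big[2\log L-54\bar fQ^2r^{-6}(3-4r+2r^2)+o(1)\big].
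\end{aligned}$$

Choose a compact interval of positive $r$ with $3/4$ and the initial value in its interior, and then a sufficiently wide interval of positive $Q$. Since $3-4r+2r^2\ge1$, the drift points inward near every side of this rectangle. The rectangle is therefore invariant, which fixes $K_1$.

The first equation drives $r$ to $3/4+o(1)$. The second then drives $\hat u^2$ to $(1+o(1))\,8\varepsilon\log L/(243\bar f)$. By (14), beyond a level depending only on $\varepsilon$,

$$\log_L\frac{\hat Z_{j+1}}{\hat Z_j}=\frac32-\frac{3\kappa\hat u_j}{2\log L}+o(\eta)=\frac32-\Big[\frac{2(\mu^2-1)\,\varepsilon}{9(\mu^2+4\mu+1)\log L}\Big]^{1/2}+o(\sqrt\varepsilon). \tag{21}$$

## 6. The critical point and the critical indices

Let $J_j$ be the set of $t$ for which $-m_-\le m_i(t)\le\eta^{1/2}$ for all $i\le j$. Each $m_i$ is continuous and nondecreasing, so the $J_j$ are nested compact intervals. Sections 4 and 5 apply to every $t_0\in J_j$.

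By the first line of (14) and the intermediate value theorem, $m_j$ maps $J_j$ onto $[-m_-,\eta^{1/2}]$. Since $\partial_tm_j=Z_j\to\infty$, the intervals shrink to a point $t_c$. Moreover $|m_j(t_c)|\le\eta^{1/2}$, since otherwise (14) would drive $m_j$ out of range.

For $t\in J_0$ with $t<t_c$, let $k$ be the last level with $t\in J_k$, and set $\xi=L^k$. Then $m_{k+1}(t)<-m_-$, so $m_k(t)\le-m_-/2\mu$. Hence

$$\int_t^{t_c}Z_k(t')\,dt'\asymp m_-.$$

Inserting (18), (19) and (21) gives the assertions (a), (b) and (c) about $\xi$.

It remains to prove (3). For $N\le k$, and for all $N$ at $t_c$, formula (5) gives $\mathbb E\chi_N\asymp\mu^N$. For $N>k$ the lower bound follows from monotonicity in $N$.

For the upper bound we replace the disorder above level $k$ by its maximum $r_k$, which is allowed by Lemma 1. Step 3 then disappears. The blocks of level $k$ become independent, with parameter $t+r_k\in I_k$. We show that ordered blocks die out, by a truncated recursion similar to that of [17].

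With large constants $K_2,K_3$, define

$$\ell_0=\frac{m_-}{4\mu},\quad \delta_i=\frac{\sqrt{\ell_0}}{K_2}\Big(\frac78\Big)^i,\quad \beta_i=K_3(i+1)\delta_i,\quad \ell_{i+1}=\frac{\mu\ell_i}{1+\mu\ell_i}-\beta_i^2.$$

Given $K_3$, choose $K_2$ so that $\beta_i^2\le\ell_0$ for all $i$. Then $\ell_0\le\ell_i\le1$, and

$$1/\ell_{i+1}=1+1/(\mu\ell_i)+O(\beta_i^2/\ell_0^2).$$

So $1+\mu\ell_i\to\mu$ geometrically.

Let $R_i$ be $R_{\ell_i}$ at level $k+i$. It vanishes exactly when $p_1\le-\ell_i$. Chebyshev's inequality gives $\mathbb P(R_0>0)=O(\Lambda^{-6})$. Also $R_0\le M+\sqrt{\ell_0}$ and $\delta_0\ge2\delta$. By (13) and the Cauchy–Schwarz inequality, $\mathbb Ee^{R_0/\delta_0}\le2$.

Suppose that $\mathbb Ee^{R_i/\delta_i}\le2$, and let $\tilde R$ be $3/4$ times the sum of $R_i$ over the $b$ sub-blocks. Then $\mathbb Ee^{4\tilde R/3\delta_i}\le2^b$. By Lemma 2 and the definition of $\ell_{i+1}$,

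$$R_{i+1}\le\tilde R\,\mathbf 1\{\tilde R>\beta_i\}.$$

For large $K_3$ it follows that

$$\mathbb Ee^{R_{i+1}/\delta_{i+1}}\le1+2^be^{-(4/3-8/7)K_3}\le2,\qquad \mathbb P(R_{i+1}>0)\le2^be^{-K_3(i+1)}.$$

By induction these bounds hold for all $i$.

Finally let $P_i=p_1+1/c_{k+i}$ at level $k+i$; it is positive by (5). If all sub-blocks have $R_i=0$, then (10) gives $p_1(s)\le-\ell_i(s)$. We use (10) again with $\ell=1/c_{k+i}$, noting that $1+\mu/c_{k+i}\ge\mu$. On the opposite event we use (8) and the Cauchy–Schwarz inequality. Together these give

$$\mathbb EP_{i+1}\le\frac{\mathbb EP_i}{1+\mu\ell_i}+Ce^{-K_3i/2}.$$

Take $e^{K_3/2}>2\mu$. Then $\mathbb EP_i\le C_\varepsilon\mu^{-i}$, with a constant independent of $k$. By (5), $\mathbb E\chi_{k+i}\le C'_\varepsilon\mu^k=C'_\varepsilon\xi^\sigma$. This proves (3) and completes the proof of the theorem. $\square$

## 7. Conclusion

In the hierarchical magnet, the dependence of the critical indices on the fractal dimension is now a theorem. Above the threshold $D\simeq2\theta_n\varepsilon$ the law $\nu=2/(3-D)$ is exact, with no logarithmic corrections, and $\nu$ does not depend on $n$, $\sigma$ or $L$.

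Below the threshold, formula (1) holds for $n\ge5$ and fails for $n=2,3$. For the Heisenberg magnet, $\nu^{-1}$ is $3/2-\varepsilon/8$ to first order, whereas (1) gives $3/2+\varepsilon/11$. For $n=1$ even the order of the correction changes. In all cases (3) gives $\gamma=\sigma\nu$, which replaces the relation $\gamma=2\nu$ used in [2].

The proof requires the hierarchical kinetic term and small $\varepsilon$ and $D$. It does not cover the translation-invariant lattice, the threshold $\theta=\theta_n$, or correlated defects for $n=1$. The random fields, Tsallis weights and dynamics discussed in [2] are not treated here.
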